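\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\m}{\mathsf m}
\newcommand{\be}{\mathbf e}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\numberwithin{equation}{section}

\title{Analytic diffeomorphisms with Lebesgue spectrum\\ on odd dimensional spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
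\maketitle

\begin{abstract}
We show that every Hopf rotation of an odd dimensional sphere of dimension at least three can be approximated, on any given complex ball, by analytic volume preserving diffeomorphisms with zero entropy and countable Lebesgue spectrum. In dimension at least five these mixing diffeomorphisms are also minimal and uniquely ergodic.
\end{abstract}

\section{Introduction}

This paper concerns the ergodic properties that an analytic volume preserving map of a sphere can have while staying close to a rotation. Let $M=\Sp^{2n-1}\subset\C^n$, $n\geq2$, let $\mu$ be its normalized volume, and let
\[
\varphi_\alpha(z)=e^{2\pi i\alpha}z,\qquad \alpha\in\T .
\]
The approximation by conjugation method of Anosov and Katok \cite{AK,FK04} gives smooth weakly mixing maps near $\varphi_\alpha$. In the analytic category, Fayad and Katok \cite{FK14} obtained uniquely ergodic maps that extend to an arbitrary complex ball $B_\Delta$ and are close to $\varphi_\alpha$ on it. Farr\'e \cite{Far} then obtained weakly mixing maps with the same analyticity and closeness. More recently Berger \cite{B1,B2} found a way to carry out analytic constructions on the annulus, the disc and $\Sp^2$, which Delaporte \cite{D1,D2} used to get ergodic examples on the last two.

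Fast approximation by periodic maps leads to rigid limits, and a rigid map is not mixing. Mixing examples are known in related settings. Fayad \cite{Fay} built analytic mixing flows on $\T^3$ from two shears that take turns, and \cite{FK04} contains smooth mixing constructions for torus actions. Wang, Yu and Zhou \cite{WYZ} have constructed smooth mixing pseudo-rotations of the disc and of $\Sp^2$, whereas analytic area preserving maps of these surfaces with zero entropy are never mixing \cite{AFLXZ}. Lebesgue spectrum has been obtained for conservative flows on $\T^2$ in \cite{FFK}, and with multiplicity one for a smooth diffeomorphism of $\T^3$ in \cite{OAI}. Our purpose is to replace weak mixing in Farr\'e's theorem by the following property.

\begin{definition}[Countable Lebesgue spectrum]
A $\mu$-preserving diffeomorphism $F$ has countable Lebesgue spectrum if the operator $u\mapsto u\circ F$ on the space $L^2_0(\mu)$ of functions of zero mean is unitarily equivalent to a countably infinite sum of bilateral shifts.
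\end{definition}

Such a map is mixing, by the Riemann--Lebesgue lemma. Our result is the following.

\begin{main}\label{main}
Let $n\geq2$, $\Delta>1$, $\varepsilon>0$ and $\alpha\in\T$. There is a volume preserving $F\in\mathrm{Diff}^\omega_\Delta(\Sp^{2n-1})$ with $|F-\varphi_\alpha|_\Delta<\varepsilon$ that has zero topological entropy and countable Lebesgue spectrum. In particular $F$ is mixing. Moreover:
\begin{itemize}
\item[i)] if $n\geq3$, then $F$ is uniquely ergodic and minimal;
\item[ii)] if $n=2$, then $F$ is the time one map of an analytic volume preserving flow.
\end{itemize}
\end{main}

\begin{remark}
We do not obtain unique ergodicity on $\Sp^3$. Our example there comes from a flow near a Hopf flow, and flows sufficiently near a Hopf flow have a closed orbit \cite{Sei}. The proof of i) uses a third complex coordinate. We do not know whether $\Sp^3$ has an analytic diffeomorphism near $\varphi_\alpha$ that is both minimal and mixing.
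\end{remark}

We approximate $F$ by conjugates of shears instead of periodic maps, and we make their spectral measures converge in total variation. Several ingredients come from earlier work. Passing from one shear to the next is inspired by \cite{Fay}. The estimate in Lemma \ref{cont} is the shearing argument used for horocycle flows in \cite{FU}, and our treatment of multiplicity is in the spirit of \cite{FFK}. The first three steps in Section \ref{holo} adapt Berger's idea of combining Runge approximation of twists with a small deformation of the complex domain \cite{B1,B2}. The fourth step brings the resulting map back to the complexified sphere, which allows us to iterate with different coordinates.

\subsection{Plan of the paper}
\begin{itemize}
\item[i)] Section \ref{spec} studies the spectrum of shears and gives a criterion for countable Lebesgue spectrum.
\item[ii)] Section \ref{constr} defines the approximating maps and describes one step of the scheme.
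\item[iii)] Section \ref{proof} states the inductive proposition and deduces Theorem \ref{main}.
\item[iv)] Section \ref{holo} constructs the conjugacies on large complex domains.
\item[v)] Sections \ref{high} and \ref{three} prove the inductive proposition for $n\geq3$ and for $n=2$.
\end{itemize}

\subsection{Preliminaries and notation}

\textbf{Analytic topology:} Complexify $\R^{2n}=\C^n$ by treating $z_j$ and $w_j=\bar z_j$ as independent variables. The Euclidean norm of $\C^{2n}$ is then given by $\frac12\sum(|z_j|^2+|w_j|^2)$, and $B_\Delta$ is the ball of radius $\Delta$. As in \cite{FK14,Far}, $F\in\mathrm{Diff}^\omega_\Delta(M)$ means that $F$ and $F^{-1}$ have bounded holomorphic extensions to $B_\Delta$. The inequality $|F-\varphi_\alpha|_\Delta<\varepsilon$ means that these can be chosen at uniform distance less than $\varepsilon$ from $\varphi_\alpha$ and $\varphi_{-\alpha}$.

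Put $r_j=z_jw_j$ and $Q=\{\sum r_j=1\}$. The sphere $M$ is the fixed set in $Q$ of $\sigma(z,w)=(\bar w,\bar z)$, and a map is called \emph{real} if it commutes with $\sigma$. The volume form extends to a nowhere vanishing holomorphic form $\Omega$ on $Q$. The \emph{tubes} $Q_R=Q\cap B_R$, $R>1$, are strictly pseudoconvex and deformation retract onto $M$.

Fix $\Lambda=\Delta+1$. By Cartan's extension theorem and the open mapping theorem, every bounded holomorphic function $f$ on $Q_\Lambda$ has an extension to $B_\Lambda$ that is bounded on $B_\Delta$ by $C_\Delta\sup|f|$. It is therefore enough to work on $Q_\Lambda$.

\medskip
\textbf{The torus action:} Write $e(t)=e^{2\pi it}$, and let $\be_1,\dots,\be_n$ be the standard basis of $\Z^n$. For $\theta\in\C^n$ let $R_\theta$ multiply $z_j$ by $e(\theta_j)$ and $w_j$ by $e(-\theta_j)$. The vector field generating $t\mapsto R_{tK}$ is denoted by $V_K$. On $M$ we use polar coordinates $z_j=\sqrt{r_j}\,e(\theta_j)$. We write $E$ for the average over $\T^n$ and, for rational $K$, $E_K$ for the average over the orbits of $V_K$. Thus $Eu$ is a function of $r=(r_1,\dots,r_n)$. The image of $\mu$ under $r$ is the Lebesgue measure of the simplex.

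For $\chi\in\Z^n$ let $\Gamma_\chi=\{\theta\in\T^n:\chi\cdot\theta=0\}$ and
\[
z^\chi=\prod_{\chi_j>0}z_j^{\chi_j}\prod_{\chi_j<0}w_j^{-\chi_j},\qquad
c_\chi=\frac{z^\chi+z^{-\chi}}2,\qquad s_\chi=\frac{z^\chi-z^{-\chi}}{2i}.
\]
On $M$ we have $c_\chi=A_\chi(r)\cos(2\pi\chi\cdot\theta)$, where $A_\chi=\prod r_j^{|\chi_j|/2}$.

\medskip
\textbf{Spectral measures:} Let $\m_F(u)$ be the spectral measure of $u\in L^2$ for $F$, and let $\Pi_F$ be the orthogonal projection onto the vectors with absolutely continuous spectral measure. The singular part of $\m_F(u)$ has mass $\|u-\Pi_Fu\|^2$. In the total variation norm,
\begin{equation}\label{tv}
\|\m_F(u)-\m_F(u')\|\leq\|u-u'\|\,(\|u\|+\|u'\|).
\end{equation}

\section{Lebesgue spectrum}\label{spec}

\subsection{Shears}

A \emph{shear} is a map $G(z)=R_{v+s(z)K}z$ of $M$, where $v\in\Q^n$, $K\in\Z^n$ is primitive, and $s$ is a nonconstant real analytic function invariant under $V_K$ and $R_v$. It preserves every smooth volume that is invariant under $V_K$ and $R_v$. We fix one such volume.

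\begin{lemma}\label{shear}
For a shear $G$, the kernel of $\Pi_G$ consists of the $V_K$-invariant functions. For every $m$ there are $\psi_1,\dots,\psi_m\in L^2_0$ such that the functions $\psi_j\circ G^l$, $1\leq j\leq m$, $l\in\Z$, are orthonormal.
\end{lemma}

\begin{proof}
Decompose $L^2$ into joint eigenspaces of the circle action of $V_K$ and of the finite order map $R_v$. On a space of weight $k$ for the circle, $G$ acts as multiplication by a constant times $e(ks)$. This gives point spectrum for $k=0$. It gives absolutely continuous spectrum for $k\neq0$, because $ds\neq0$ almost everywhere.

For each $k$ choose $\chi$ with $\chi\cdot K=k$. If $|k|(\max s-\min s)>1$, the spectral measure of $z^\chi$ is equivalent to Lebesgue measure, so its cyclic space contains a vector with orthonormal iterates. Different values of $k$ give orthogonal cyclic spaces.
\end{proof}

The next lemma shows that the absolutely continuous part of the spectrum is stable as long as the shearing is not interrupted.

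\begin{lemma}\label{cont}
Let $v\in\Q^n$, and let $\mu'$ be a smooth $R_v$-invariant volume on $M$. Let $X_\eta$ be smooth vector fields that preserve $\mu'$, commute with $R_v$, and tend to $X_0$ in $C^\infty$. Let $O$ be an open set of full measure, each compact subset of which lies in a compact subset of $O$ invariant under $R_v$ and all these flows. Suppose that on $O$
\[
[Y_\eta,X_\eta]=f_\eta X_\eta,
\]
where $Y_\eta\to Y_0$ and $f_\eta\to f_0$ in $C^\infty_{\rm loc}(O)$, and $f_0$ has no zero. Put $G_\eta=R_v\circ\exp X_\eta$. Then $\|\m_{G_\eta}(u)-\m_{G_0}(u)\|\to0$ for every $u$ orthogonal to the $X_0$-invariant functions.
\end{lemma}

\begin{proof}
Fix a compact invariant set $C\subset O$ and smooth functions $u,\psi$ supported in $C$. We drop the index $\eta$; all estimates are uniform when $X_\eta$ is close to the limit. Let $\phi^t$ be the flow of $X$ and $s_t=\int_0^tf\circ\phi^a\,da$. Then $|s_t|\geq c|t|$ on $C$, and
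\[
Y(u\circ\phi^t)=(Yu)\circ\phi^t+s_t\,(Xu)\circ\phi^t .
\]
Indeed both sides solve $(\partial_t-X)D=f\cdot(Xu)\circ\phi^t$ and agree at $t=0$. The same identity applied to $f$, followed by an integration by parts in time, gives
\[
Ys_t=\int_0^t(Yf-f^2)\circ\phi^a\,da+s_t\,f\circ\phi^t=O(|t|)\quad\text{on }C.
\]
Integrating by parts along $Y$ we obtain
\[
\int (Xu)\circ\phi^t\,\psi\,d\mu'=\int\big(Y(u\circ\phi^t)-(Yu)\circ\phi^t\big)\frac{\psi}{s_t}\,d\mu'=O(1/|t|),
\]
with a constant that depends on $\psi$ only through its $C^1$ norm.

Take for $\psi$ the finitely many functions $\overline{X_\eta u}\circ R_v^{-l}$. We see that the $l$-th Fourier coefficient of $\m_{G_\eta}(X_\eta u)$ is $O(1/|l|)$, uniformly in $\eta$. Each coefficient converges to that of $\m_{G_0}(X_0u)$. Hence the spectral densities converge in $L^2$, and so in $L^1$. By \eqref{tv} the conclusion holds for $X_0u$, and then for the closure of $X_0C_c^\infty(O)$. This closure is the orthogonal complement of the invariant functions.
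\end{proof}

\subsection{Criterion for Lebesgue spectrum}

\begin{lemma}[Criterion for Lebesgue spectrum]\label{crit}
Let $F_m\to F$ uniformly, all of them $\mu$-preserving diffeomorphisms, and put $\varepsilon_m=8^{-m}$. Let $\cU_1\subset\cU_2\subset\cdots$ be finite sets of vectors of norm at most $2$ whose union spans a dense subspace of $L^2_0$. Assume that:
\begin{itemize}
\item[a)] for $u\in\cU_m$, both $\|u-\Pi_{F_m}u\|$ and $\|\m_{F_{m+1}}(\Pi_{F_m}u)-\m_{F_m}(\Pi_{F_m}u)\|$ are at most $\varepsilon_m$;
\item[b)] $\cU_m$ contains the vectors $\psi_j+i^l\psi_k$ $(1\leq j,k\leq m,\ 0\leq l\leq3)$ for some $\psi_1,\dots,\psi_m$ whose iterates under $F_m$ form an orthonormal family.
\end{itemize}
Then $F$ has countable Lebesgue spectrum.
\end{lemma}

\begin{proof}
By a) and \eqref{tv}, $\|\m_{F_{m+1}}(u)-\m_{F_m}(u)\|\leq9\varepsilon_m$ for $u\in\cU_m$. These measures therefore converge in total variation. Their limit is $\m_F(u)$, since the Fourier coefficients converge. Their singular parts tend to zero, so the spectrum of $F$ on $L^2_0$ is absolutely continuous.

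Let $(f_{jk})$ be the matrix of cross spectral densities, for $F$, of the vectors in b). Polarization gives $\|f_{jk}-\delta_{jk}\|_{L^1}\leq11\varepsilon_m$. The matrix is invertible wherever $\sum|f_{jk}-\delta_{jk}|<1$. So the spectral multiplicity is at least $m$ outside a set of Lebesgue measure at most $11m^2\varepsilon_m$. It is therefore infinite almost everywhere.
\end{proof}

\section{Construction of the map}\label{constr}

A \emph{conjugacy} is a real, locally biholomorphic map $H$ from a neighbourhood of $\overline{Q}_{\Lambda+1}$ to $Q$ that restricts to an orientation preserving diffeomorphism of $M$. It need not be injective on the complex domain. The symbol $H^{-1}$ always refers to the restriction to $M$, and we write $\hat u=u\circ H^{-1}$.

\begin{definition}[Admissible maps, $n\geq3$]\label{adm}
Let $H$ be a conjugacy with $H^*\Omega=\Omega$. Let $v\in\Q^n$, $b\in\R\setminus\{0\}$, $K\in\Z^n$ primitive and $\chi\in\Z^n\setminus\{0\}$ satisfy $\chi\cdot K=0$ and $\chi\cdot v\in\Z$. Put
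\[
G(z)=R_{v+bc_\chi(z)K}\,z,\qquad F=H^{-1}\circ G\circ H .
\]
We say that $F$ is admissible with data $(H,v,K,\chi,b)$ if $F^{\pm1}$ extend holomorphically to a neighbourhood of $\overline Q_\Lambda$ and map $\overline Q_\Lambda$ into $Q_{\Lambda+1}$.
\end{definition}

For $n=2$ we write $r=r_1$, and $\partial_r$ is taken with $\theta$ fixed.

\begin{definition}[Admissible maps, $n=2$]
Let $H$ be a conjugacy, and let $\rho$ be the density of $H_*\mu$ with respect to $\mu$. Let $\omega\in\Q^2$ be a positive multiple of a pair of coprime integers, both at least $2$. Define a holomorphic vector field $X$ by $i_X\Omega=H^*(i_{V_\omega}\Omega)$. Its time one map $F$ is admissible with data $(H,\omega)$ if the time $t$ maps, $|t|\leq1$, send $\overline Q_\Lambda$ into $Q_{\Lambda+1}$, and
\begin{equation}\label{twist}
\inf_{0<r<1}\partial_rE_\omega\rho>0 .
\end{equation}
\end{definition}

The field $X$ preserves $\Omega$, and $H_*X=V_\omega/\rho$ on $M$. Put $P=E_\omega\rho$ and solve $V_\omega\psi=\rho/P-1$. The map $z\mapsto R_{\psi(z)\omega}z$ sends $V_\omega/\rho$ to $V_\omega/P$ and $\rho\mu$ to $P\mu$.

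Thus in both cases an admissible map preserves $\mu$ and is analytically conjugate to a shear on $M$. In particular Lemma \ref{shear} applies to it, and $\|DF^l\|=O(l)$ on $M$. For $n=2$, $\ker\Pi_F$ is the space of $X$-invariant functions.

We denote by $|F'-F|$ the uniform distance on $\overline Q_\Lambda$ between the maps and between their inverses. For $n=2$ we add the uniform distance between the vector fields. We say that $F'$ tends to $F$ \emph{spectrally} if $|F'-F|\to0$ and $\|\m_{F'}(u)-\m_F(u)\|\to0$ for every $u$ in the range of $\Pi_F$. In that case also $\Pi_{F'}u\to u$ for those $u$.

\subsection{Plan for one step of the construction}

The singular part of $u$ is its average along the direction of the shear. We make this average small by repeating two operations.
\begin{itemize}
\item[1)] We add a slow motion in a new direction of the torus. For $n\geq3$ this motion averages the old shear to zero. Its speed is not constant, so a new shear has taken over before the old one stops acting. For $n=2$ we simply tilt $\omega$. Lemma \ref{cont} applies to both perturbations.
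\item[2)] We change $H$ by a map that commutes with the shear but moves the tori $r=\mathrm{const}$. This acts on the torus averages of test functions by a Markov operator. For $n\geq3$ the map acts on two coordinates while the shear depends on a third. It can then move the sets $\{z_j=0\}$ as well, which gives unique ergodicity.
\end{itemize}

\section{Proof of Theorem \ref{main}}\label{proof}

\begin{proposition}[Inductive step]\label{step}
Let $F$ be admissible, $\cU$ a finite subset of the range of $\Pi_F$, $\cV$ a finite set of continuous functions of zero mean, and $\varepsilon>0$. There is an admissible $F'$ such that:
\begin{itemize}
\item[i)] $|F'-F|<\varepsilon$;
\item[ii)] $\|\m_{F'}(u)-\m_F(u)\|<\varepsilon$ for $u\in\cU$;
\item[iii)] $\|u-\Pi_{F'}u\|<\varepsilon$ for $u\in\cV$;
\item[iv)] if $n\geq3$, then $|\int u\,d\nu|<\varepsilon$ for $u\in\cV$ and every $F'$-invariant probability measure $\nu$.
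\end{itemize}
\end{proposition}

\begin{remark}\label{chain}
We will reach $F'$ by finitely many spectral approximations, each chosen after the preceding ones. Properties i) and ii) then hold if these approximations are close enough. Indeed, after each of them we replace $\cU$ by its projection on the new absolutely continuous subspace, and \eqref{tv} controls the error.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
We first find an admissible $F_0$ arbitrarily close to $\varphi_\alpha$ on $\overline Q_\Lambda$. Represent $\alpha$ in $(0,1]$. For $n\geq3$ take $H=\id$, a rational $v$ close to $(\alpha,\dots,\alpha)$, $K=\be_1$, $\chi$ a suitable multiple of $\be_2$, and $b$ small. For $n=2$ take $\omega$ close to $(\alpha,\alpha)$ and
\[
H(z,w)=\big(1+(\lambda^2-1)r_1\big)^{-1/2}(\lambda z_1,z_2,\lambda w_1,w_2),
\]
with $\lambda>1$ close to $1$. Then $\rho=\lambda^2(\lambda^2-(\lambda^2-1)r)^{-2}$, which satisfies \eqref{twist}.

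Let $(u_m)$ be dense in the unit ball of the continuous functions of zero mean, and let $\cU_0=\emptyset$. Given $F_{m-1}$ and $\cU_{m-1}$, apply Proposition \ref{step} with $\cU=\Pi_{F_{m-1}}\cU_{m-1}$ and an error smaller than $\varepsilon_m/2$. Let $\cV$ consist of $u_1,\dots,u_m$ and of continuous zero mean functions that approximate the elements of $\cU_{m-1}$ within $\varepsilon_m/2$ in $L^2$. Call the resulting map $F_m$. Form $\cU_m$ by adding to $\cU_{m-1}$ the function $u_m$ and the vectors in Lemma \ref{crit} b), which exist by Lemma \ref{shear}.

There is $l_m$ with $\|DF_m^{l_m}\|<e^{l_m/m}$ on $M$. This inequality is an open condition on $F_m$. So is iv), by weak compactness of probability measures. We take all later errors so small that $(F_m)$ converges, the limit $F$ satisfies these conditions for every $m$, and $|F-\varphi_\alpha|_\Delta<\varepsilon$. The inverses converge too, so $F\in\mathrm{Diff}^\omega_\Delta(M)$, and $F$ preserves $\mu$.

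By Lemma \ref{crit}, $F$ has countable Lebesgue spectrum. Its topological entropy is at most $(2n-1)l_m^{-1}\log\|DF^{l_m}\|\leq(2n-1)/m$ for every $m$, hence zero. If $n\geq3$, every invariant probability measure annihilates every $u_j$, so it equals $\mu$. As $\mu$ has full support, $F$ is minimal. If $n=2$, the vector fields converge on $Q_\Lambda$, and $F$ is the time one map of their limit.
\end{proof}

\section{Holomorphic conjugacies}\label{holo}

Let $\chi=(\chi_1,\chi_2,0,\dots,0)$ be primitive. We treat two cases together.
\begin{itemize}
\item[I.] $\chi_2=1$. Put $\kappa=0$, $d(t)=\operatorname{Re}t$ and $\Sigma=(-\infty,0]$.
\item[II.] $n=2$. Put $\kappa=1$, $d(t)=\min(\operatorname{Re}t,1-\operatorname{Re}t)$ and $\Sigma=(-\infty,0]\cup[1,\infty)$.
\end{itemize}
Complete $\chi$ to a basis $\chi,\chi^*$ of $\Z^2$, with $\chi^*=\be_1$ in Case I. On $\{r_1\notin\Sigma\}\subset Q$ put $\zeta_j=z_j/\sqrt{r_j}$, using principal branches, and
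\[
x=\sqrt{\kappa+r_2}\;\zeta_1^{\chi_1}\zeta_2^{\chi_2},\quad
y=\sqrt{\kappa+r_2}\;\zeta_1^{-\chi_1}\zeta_2^{-\chi_2},\quad
\zeta=\zeta_1^{\chi^*_1}\zeta_2^{\chi^*_2},\quad p=(z_j,w_j)_{j\geq3}.
\]
In Case I these formulas read $x=z_2\zeta_1^{\chi_1}$, $y=w_2\zeta_1^{-\chi_1}$, $\zeta=\zeta_1$, and make sense for all $r_2$. On $\mathcal Y=\C^2\times\C^*\times\C^{2n-4}$ define, for $a\in\R$,
\[
t_a=1+\kappa-\sum_{j\geq3}r_j-(x-a)(y-a),\qquad t=t_0 .
\]
Then $\iota=(x,y,\zeta,p)$ is a biholomorphism from $\{r_1\notin\Sigma\}$ onto $\{t\notin\Sigma\}$, and $r_1=t\circ\iota$. It carries $\Omega$ to a constant multiple of $dx\wedge dy\wedge d\zeta/\zeta\wedge dp$. The torus action and $\sigma$ extend to $\mathcal Y$. The group $\Gamma_\chi$ fixes $x$ and $y$, and $\sigma$ sends $(x,y)$ to $(\bar y,\bar x)$.

Let $\beta$ be a smooth real function with compact support in $\{t\in\R:d(t)>0\}$. On the real points, where $y=\bar x$, let $g_\beta$ be the time one map of
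\[
\dot x=i\nabla_x\big(\beta(t)\operatorname{Re}x\big),\qquad \zeta,\ p\text{ fixed}.
\]
Extended by the identity, $g_\beta$ is a smooth volume preserving diffeomorphism of $M$ that commutes with $\Gamma_\chi$. Its expression in the variable $x$ does not depend on $\chi$. Since the Hamiltonian is odd in $x$,
\begin{equation}\label{odd}
g_\beta^{-1}(x)=g_{-\beta}(x)=-g_\beta(-x).
\end{equation}

\begin{proposition}\label{approx}
For every $R>1$ there are real holomorphic maps $h_k:Q_R\to Q$, commuting with $\Gamma_\chi$, such that $h_k^*\Omega=\Omega$, $h_k\to g_\beta$ in $C^2(M)$, and $p\circ h_k\to p$ uniformly on $Q_R$.
\end{proposition}

In this section, \emph{invariant} and \emph{equivariant} refer to the compact group generated by $\Gamma_\chi$ and $\sigma$. We need an equivariant form of a standard gluing lemma (compare \cite{For}). It rests on the following fact \cite{Ker,HL}. On a smoothly bounded, relatively compact, strictly pseudoconvex domain in a Stein manifold, the equation $\bar\partial u=\phi$ for bounded closed $(0,1)$-forms has a linear solution operator that is bounded in the supremum norm.

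\begin{lemma}\label{glue}
Let $D\Subset D'$ be tubes, and let $O_0,O_1$ be invariant open sets covering $D'$. There are invariant open sets $O\Subset O_0\cap O_1$ and $U_i\Subset O_i$, with $D\subset U_0\cup U_1$, that have the following property. If $\gamma:O\to Q$ is holomorphic, equivariant and uniformly close enough to the identity, there are equivariant holomorphic maps $\alpha_i:U_i\to O_i$ such that
\[
\gamma\circ\alpha_1=\alpha_0\quad\text{on }U_0\cap U_1,
\]
and $\alpha_i\to\id$ in $C^2$ as $\gamma\to\id$.
\end{lemma}

\begin{proof}
Choose a tube $D''$ with $D\Subset D''\Subset D'$, and invariant open sets $O_i'\Subset O_i$ covering $\overline{D''}$. Put $W_i=O_i'\cap D''$. Choose $U_i\Subset W_i$ and $O\Supset W_0\cap W_1$ as in the statement. Let $\vartheta,1-\vartheta$ be a smooth partition of unity on $\overline{D''}$ subordinate to $O_1',O_0'$.

For $f$ bounded and holomorphic on $W_0\cap W_1$, solve $\bar\partial u=f\bar\partial\vartheta$ on $D''$. Then $S_0f=\vartheta f-u$ and $S_1f=(\vartheta-1)f-u$ are bounded and holomorphic on $W_0$ and $W_1$, and $S_0f-S_1f=f$. Apply this to equivariant maps with values in $\C^{2n}$ and average the results over the group. We get bounded real linear operators $S_i$ between spaces of equivariant maps.

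Near $Q$ put $\ell=(\sum r_j)^{1/2}$ and $\pi(z)=z/\ell(z)$, and write $\ell(z)\gamma(\pi(z))=z+c(z)$. The map $c$ is $C^1$-small on a fixed neighbourhood of $\overline{W_0\cap W_1}$ in $\C^{2n}$. Hence $f\mapsto c\circ(\id+S_1f)$ is a contraction of a small ball. Its fixed point $f$ tends to zero with $c$, and satisfies
\[
(\id+c)\circ(\id+S_1f)=\id+S_0f.
\]
Take $\alpha_i=\pi\circ(\id+S_if)$ and use Cauchy's estimates on $U_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
Fix tubes $Q_R\Subset D_2\Subset D_1\Subset D_0$, and $\delta>0$ such that $\beta=0$ where $d\leq6\delta$. Put
\[
C_0=\iota\big(\overline{D_0}\cap\{d(r_1)\geq\delta\}\big),\qquad
Z=\{t\in\Sigma,\ |x|=|y|,\ p\in p(C_0)\}\subset\mathcal Y .
\]

\emph{Step 1. Twists.} For a function $f$ consider the twist
\[
(x,y)\mapsto\big(a+e^{if(t_a)}(x-a),\ a+e^{-if(t_a)}(y-a)\big),
\]
which fixes $\zeta$ and $p$ and preserves $t_a$. If $f$ is a real polynomial, it is an equivariant volume preserving automorphism of $\mathcal Y$. For smooth $f$ it is defined on the real points.

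Let $B'=\beta$. On the real points, the flow of the Hamiltonian $B(t_a)$ consists of twists with $f$ a multiple of $\beta$. Moreover $(B(t_a)-B(t_0))/2a\to\beta(t)\operatorname{Re}x$ smoothly as $a\to0$. By the Lie--Trotter formula, $g_\beta$ can be approximated in $C^2$ by a product of finitely many, say $N$, such twists. Their centres $a_l$ belong to $\{0,a\}$, and $a>0$ is as small as we wish.

\emph{Step 2. Polynomial twists.} We measure distances in $(x,y)$, with $\zeta$ and $p$ fixed. For $a$ and $\varepsilon$ small and $a'\in\{0,a\}$,
\begin{align}
d(t_{a'})&<5\delta\quad\text{within distance $\varepsilon$ of }C_0\cap\{d(t)\leq4\delta\},\label{near1}\\
d(t_{a'})&<\delta\phantom{5}\quad\text{within distance $\varepsilon$ of }Z.\label{near2}
\end{align}
The first inequality follows from compactness. For the second, note that on $Z$ we have $d(t)\leq\min(0,1-|t|)$ and $|x|^2=|y|^2\leq C+|t|$. Passing from $t$ at a point of $Z$ to $t_{a'}$ at a nearby point changes the value by at most $C(a+\varepsilon)(1+|t|^{1/2})$.

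For each $T$, the compact set $\{d\leq5\delta,\ |t|\leq T\}\cup[-T,T]$ has connected complement. Apply Mergelyan's theorem to $\beta''$, extended by zero, integrate twice and symmetrize. We obtain real polynomials that approximate $\beta$ in $C^2([-T,T])$ and are arbitrarily small on the first part of this set.

We can thus replace the $N$ twists, one after the other, by polynomial twists $A_1,\dots,A_N$. With $C_l=A_l(C_{l-1})$, we require that $A_l$ moves by less than $\varepsilon/N$ each point of $C_{l-1}$ at which $d(t_{a_l})\leq5\delta$. We also require that $A=A_N\circ\dots\circ A_1$ be $C^2$-close to $g_\beta$ on the real points of $C_0$.

By \eqref{near1} and induction, $A$ moves the points of $C_0\cap\{d(t)\leq4\delta\}$ by less than $\varepsilon$. We claim also that
\begin{equation}\label{avoid}
A(C_0)\cap Z=\emptyset .
\end{equation}
Suppose that $q_0\in C_0$, $q_l=A_l(q_{l-1})$ and $q_N\in Z$. If $q_l$ is within $\varepsilon$ of $q_N$, then $d(t_{a_l}(q_{l-1}))=d(t_{a_l}(q_l))<\delta$ by \eqref{near2}, so $|q_l-q_{l-1}|<\varepsilon/N$. By backward induction $q_0$ is within $\varepsilon$ of $q_N$. Then $d(t(q_0))<\delta$, which contradicts $q_0\in C_0$.

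\emph{Step 3. First gluing.} Apply Lemma \ref{glue} to $D_1\Subset D_0$, to the subsets $O_0=\{d(r_1)<4\delta\}$ and $O_1=\{d(r_1)>\delta\}$ of $D_0$, and to $\gamma=\iota^{-1}A\iota$. These sets do not depend on $A$, and $\gamma$ is $O(\varepsilon)$-close to the identity. We get $U_i$ and $\alpha_i$, with $\alpha_i$ as close to the identity as we wish. The map
\[
\phi=A\iota\alpha_1:U_1\to A(C_0)
\]
equals $\iota\alpha_0$ on $U_0\cap U_1$. As $\gamma$ preserves $\Omega$, the forms $\alpha_i^*\Omega$ define a single holomorphic form $\Omega'$ on $D_1$, which is close to $\Omega$. From now on $A$ and $\alpha_i$ are fixed.

\emph{Step 4. Return to $Q$.} We cannot apply $\iota^{-1}$ at the points where $t\circ\phi\in\Sigma$. By \eqref{avoid}, there is $\delta'\in(0,\delta/4)$ such that $|x|\neq|y|$ at all points of $A(C_0)$ with $\operatorname{dist}(t,\Sigma)\leq2\delta'$. The open sets
\begin{align*}
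W_0&=U_0\cup\{z\in U_1:\operatorname{dist}(t\circ\phi,\Sigma)>\delta'\},\\
W_\pm&=\{z\in U_1:\operatorname{dist}(t\circ\phi,\Sigma)<2\delta',\ \pm(|x\circ\phi|-|y\circ\phi|)>0\}
\end{align*}
cover $D_1$. The sets $W_+$ and $W_-$ are disjoint, are exchanged by $\sigma$, and meet neither $U_0$ nor $M$. On $W_0$ the maps $\alpha_0$ and $\iota^{-1}\phi$ define one equivariant map $h^0$. It satisfies $(h^0)^*\Omega=\Omega'$ and is $C^2$-close to $g_\beta$ on $M$.

In the formula for $\iota^{-1}$, the coordinate $z_1$, and in Case II also $z_2$, is a Laurent monomial in $x,\zeta$ times $e^{\ell_j(t)}$, with $\ell_j$ holomorphic on $\C\setminus\Sigma$. The corresponding $w_j$ is $r_j/z_j$, where $r_1=t$ and, in Case II, $r_2=1-t$. The other coordinates are holomorphic on $\mathcal Y$. By Runge's theorem there are polynomials converging to $\ell_j$ locally uniformly on $\C\setminus\Sigma$. Substituting them for $\ell_j$ gives holomorphic maps
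\[
\iota_+:\{x\neq0\}\to Q .
\]
Where $t\notin\Sigma$ we have $\iota_+=R_{\theta(t)}\iota^{-1}$, with $\theta(t)\to0$ locally uniformly. By analytic continuation, $\iota_+$ preserves volume and commutes with the torus everywhere. It also preserves $p$.

Define $h^1=\iota_+\phi$ on $W_+$ and $h^1=\sigma\iota_+\phi\,\sigma$ on $W_-$. This map is equivariant, and $(h^1)^*\Omega=\Omega'$. It tends to $h^0$ locally uniformly on $W_0\cap(W_+\cup W_-)$. Since $h^0$ is a fixed local biholomorphism, on any invariant relatively compact part of this overlap we can write $h^1=h^0\circ\gamma'$, with $\gamma'$ equivariant and $\gamma'\to\id$.

Apply Lemma \ref{glue} to $D_2\Subset D_1$, the cover $W_0$, $W_+\cup W_-$, and $\gamma'$. It gives $\alpha_i'\to\id$ with $h^1\alpha_1'=h^0\alpha_0'$ on the overlap. These two maps define an equivariant holomorphic map $h:D_2\to Q$. The form $h^*\Omega$ is close to $\Omega$, the map $h$ is $C^2$-close to $g_\beta$ on $M$, and $p\circ h=p\circ\alpha_i\circ\alpha_j'$ is close to $p$.

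\emph{Step 5. Volume.} Since $h$ restricts to an orientation preserving diffeomorphism of $M$, the form $h^*\Omega-\Omega$ has zero integral on $M$. The tube $D_2$ is Stein and deformation retracts onto $M$, so this form equals $d\xi$ for a holomorphic form $\xi$. By the open mapping theorem we can take $\xi$ small on a fixed neighbourhood of $\overline Q_R$, and we average it to make it real and $\Gamma_\chi$-invariant. Following Moser \cite{Mo}, define $X_s$ by $i_{X_s}(\Omega+s\,d\xi)=-\xi$. The time one map $\Psi$ of $X_s$ is equivariant and close to the identity near $\overline Q_R$, and $\Psi^*h^*\Omega=\Omega$. The map $h\circ\Psi$ has all the required properties.
\end{proof}

\section{Proof of the inductive proposition for $n\geq3$}\label{high}

Let $F$ be admissible with data $(H,v,K,\chi,b)$, and let $G$ be its shear. By analytic continuation, $H\circ F^{\pm1}=G^{\pm1}\circ H$ on $\overline Q_\Lambda$. We will use the following consequence twice. Suppose that $\tilde G$ is a diffeomorphism of $M$ such that $\tilde G^{\pm1}$ extend holomorphically and tend to $G^{\pm1}$ on a fixed neighbourhood of $H(\overline Q_\Lambda)$. Then $H^{-1}\tilde GH$ and its inverse extend near $\overline Q_\Lambda$ and tend to $F^{\pm1}$. To see this, apply to $\tilde G^{\pm1}(H(z))$ the local inverse of $H$ at $F^{\pm1}(z)$.

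\subsection{Changing the direction of the shear}

Choose a primitive $L\in\Z^n$ and $\chi'\in\Z^n\setminus\{0\}$ with
\begin{equation}\label{switch}
\chi\cdot L\neq0,\qquad\chi'\cdot K=\chi'\cdot L=0,\qquad\chi'\cdot v\in\Z .
\end{equation}
Because $n\geq3$, such a $\chi'$ exists for every $L$. The last condition is obtained by passing to a multiple, and we will not mention it again. Choose $\delta>0$ such that $S=1+\delta c_{\chi'}$ satisfies $|S-1|<1/2$ on $H(\overline Q_{\Lambda+1})$. For rational $\eta>0$ put
\[
X_\eta=bc_\chi V_K+\eta SV_L,\qquad G_\eta=R_v\circ\exp X_\eta,\qquad F_\eta=H^{-1}G_\eta H .
\]
The flow of $X_\eta$ is entire, being given by
\begin{equation}\label{flow}
\exp(tX_\eta)z=R_{t\eta S(z)L+\tau K}\,z,\qquad\tau=b\int_0^tc_\chi(R_{a\eta S(z)L}z)\,da .
\end{equation}

\begin{lemma}\label{change}
For small $\eta$, the map $F_\eta$ is admissible with data $(\Theta H,v+\eta L,L,\chi',\eta\delta)$. Here $\Theta$ commutes with $V_K$ and preserves the Haar measure of each torus orbit in $M$. As $\eta\to0$, $F_\eta$ tends to $F$ spectrally, and $\|u-\Pi_{F_\eta}u\|\to\|E_LE_K\hat u\|$ for every $u\in L^2$.
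\end{lemma}

\begin{proof}
By \eqref{flow}, $G_\eta^{\pm1}\to G^{\pm1}$ locally uniformly on $Q$, so $|F_\eta-F|\to0$. On $\{S\neq0\}$ put
\[
\Theta(z)=R_{T(z)K}z,\qquad T=-\frac{b\,s_\chi}{2\pi\eta(\chi\cdot L)S}.
\]
The function $T$ is invariant under $V_K$ and $R_v$. Hence $\Theta$ commutes with both, and preserves $\Omega$ and the Haar measures. Also $X_\eta T=-bc_\chi$, so $\Theta_*X_\eta=\eta SV_L$. Thus $\Theta G_\eta\Theta^{-1}=R_{v+\eta SL}$, which is the announced shear.

We now apply Lemma \ref{cont}. Let $O$ be the set where all $r_j>0$, $dA_\chi\neq0$ on the simplex, and $\sin(2\pi\chi'\cdot\theta)\neq0$. It is open, has full measure, and is invariant under the compact group generated by $R_v$, $V_K$ and $V_L$. Choose a vector field $Y^0$ in the variables $r$ with $Y^0A_\chi=A_\chi$. By \eqref{switch}, $\chi$ and $\chi'$ are independent, so there is $J\in\R^n$ with $\chi\cdot J=0$ and $\chi'\cdot J=1$. On $O$ we have $V_JS\neq0$, and we put
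\[
Y=Y^0+\frac{S-Y^0S}{V_JS}\,V_J .
\]
This field commutes with $V_K$ and $V_L$, and satisfies $Yc_\chi=c_\chi$ and $YS=S$. Hence $[Y,X_\eta]=X_\eta$. The invariant functions of $X_0$ are those of $V_K$, so the convergence is spectral.

Finally, by Lemma \ref{shear}, $\ker\Pi_{G_\eta}$ is the space of $X_\eta$-invariant functions. The field $X_\eta$ commutes with $V_K$ and acts as $\eta SV_L$ on $V_K$-invariant functions. The projection of $E_K\hat u$ on this kernel is therefore $E_LE_K\hat u$. The projection of $\hat u-E_K\hat u$ tends to zero by spectral convergence.
\end{proof}

\begin{lemma}\label{equi}
Given finitely many polynomials $f$ in $(z,\bar z)$, one can choose $L$ so that, for each of them, $E_Lf=Ef$ and
\[
\sup_\nu\Big|\int(f-Ef)\,d\nu\Big|\to0\quad\text{as }\eta\to0,
\]
where $\nu$ runs over the $G_\eta$-invariant probability measures on $M$.
\end{lemma}

\begin{proof}
Each $f-Ef$ is a finite sum of functions $f_k$ with $k\neq0$ and $f_k\circ R_\theta=e(k\cdot\theta)f_k$. If $k\cdot K\neq0$, then $k$ is not proportional to $\chi$. We can therefore choose a primitive $L$ with $\chi\cdot L\neq0$ such that, for all the $k$ that occur,
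\[
k\cdot L\neq0,\qquad\text{and}\qquad \frac{k\cdot L}{\chi\cdot L}\notin\Z\ \text{ whenever }k\cdot K\neq0 .
\]
Let $\eta_j\to0$, and let $\nu_j$ be ergodic for $G_{\eta_j}$. It is enough to prove that $\int f_k\,d\nu_j\to0$ along a subsequence. The invariant functions $S$ and $A_\chi$ take constant values $S_j$ and $A_j$ on the support of $\nu_j$. We may assume that $\nu_j\to\nu$ and $A_j\to A$. There are three cases.

\emph{Suppose $k\cdot K=0$.} Then $G_{\eta_j}$ multiplies $f_k$ by $e(k\cdot v+\eta_jS_j\,k\cdot L)$. This constant differs from $1$ for large $j$, so $\int f_k\,d\nu_j=0$.

\emph{Suppose $k\cdot K\neq0$ and $A>0$.} The map $G_{\eta_j}$ rotates the angle $\chi\cdot\theta$ by $\eta_jS_j\,\chi\cdot L$, which is nonzero and tends to zero. So this angle is uniformly distributed under $\nu$. The measure $\nu$ is $G$-invariant, and $G$ multiplies $f_k$ by $e(k\cdot v+bc_\chi\,k\cdot K)$. This factor is $G$-invariant and differs from $1$ almost everywhere for $\nu$. The Birkhoff averages of $f_k$ thus tend to zero, and $\int f_k\,d\nu=0$.

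\emph{Suppose $k\cdot K\neq0$ and $A=0$.} Put $t_j=(\eta_jS_j|\chi\cdot L|)^{-1}$ and $R^*=R_{L/|\chi\cdot L|}$. By \eqref{flow}, $\exp(t_jX_{\eta_j})=R^*$ on the support of $\nu_j$. Let $q$ be the order of $R_v$, and let $l_j$ be a multiple of $q$ with $|l_j-t_j|\leq q$. Since $|X_{\eta_j}|=O(A_j+\eta_j)$ on $\{A_\chi=A_j\}$, the distance between $G_{\eta_j}^{l_j}$ and $R^*$ on the support of $\nu_j$ tends to zero. Hence $\nu$ is $R^*$-invariant. As $R^*$ multiplies $f_k$ by a constant different from $1$, we get $\int f_k\,d\nu=0$.
\end{proof}

\subsection{Moving the tori}

Put $a=1/(40n)$, and fix $\beta\in C_c^\infty(0,\infty)$ with $\beta=a$ on $[1/(4n),1]$. For $i\neq j$ let $g_{ij}$ be the map $g_\beta$ of Case I, with the indices $i,j$ in place of $1,2$. For a continuous function $\Phi$ of $r$ put
\[
\cP_{ij}\Phi=E(\Phi\circ g_{ij}).
\]
This is a Markov operator on the continuous functions on the simplex. It preserves Lebesgue measure, and it does not depend on the integer $\chi_1$ used to define $g_{ij}$.

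\begin{lemma}\label{move}
Let $\cV$ be a finite set of continuous functions and let $i\neq j$. By finitely many arbitrarily close spectral approximations, we can pass from $F$ to an admissible map with conjugacy $H'$ such that $E(u\circ H'^{-1})$ is arbitrarily close to $\cP_{ij}E(u\circ H^{-1})$, uniformly, for every $u\in\cV$.
\end{lemma}

\begin{proof}
Fix $k\notin\{i,j\}$. We first apply Lemma \ref{change} five times. This does not change the functions $E\hat u$. The successive choices of $(L,\chi')$ are as follows.
\begin{itemize}
\item[1.] $L^1$ is not proportional to $\be_k$, and $\chi^1$ is arbitrary, subject to \eqref{switch}.
\item[2.] $L^2$ has no zero component, $\chi^1\cdot L^2\neq0$, and $\be_k\notin\operatorname{span}(L^1,L^2)$. We can then take $\chi^2$ with $\chi^2\cdot\be_k\neq0$.
\item[3.] $L^3=\be_k$, and $\chi^3$ is a multiple of $L^2_j\be_i-L^2_i\be_j$.
\item[4.] $L^4=\be_i$, and $\chi^4$ is a multiple of $\be_j$. Here we take $\eta=1/(q^2l)$, where $q$ is a common denominator of the current $v$ and $l$ is large. The new $v_i$ has reduced denominator $q^2l$. Hence $v_j-Nv_i\in\Z$ for all $N$ in an arithmetic progression.
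\item[5.] Approximate the current functions $\hat u$ uniformly by polynomials, and take $N$ in this progression larger than their degrees. Then $L^5=\be_i+N\be_j$, and $\chi^5$ is a multiple of $\be_k$.
\end{itemize}

Rename the resulting data $(H,v,K,\chi,b)$, and put $\xi=\be_j-N\be_i$. Then $\xi\cdot K=0$ and $\xi\cdot v\in\Z$, while $c_\chi$ depends only on $(z_k,w_k)$. The last map $\Theta$ commutes with $V_{\be_i}$. So the transforms by $\Theta$ of our polynomials contain only weights in $(-N,N)$ for $V_{\be_i}$. No nonzero multiple of $\xi$ has such a weight. It follows that the average of $\hat u$ over $\Gamma_\xi$ is uniformly as close to $E\hat u$ as we wish.

Apply Proposition \ref{approx} to $\xi$ and $-\beta$, on a tube containing $H(\overline Q_{\Lambda+1})$. We get maps $h$ with $h^{-1}\to g_{ij}$ on $M$ and $c_\chi\circ h\to c_\chi$ on the tube. The map $\tilde G=h^{-1}Gh$ and its inverse extend by
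\[
\tilde G^{\pm1}(z)=R_{\pm(v+bc_\chi(h(z))K)}\,z,
\]
and tend to $G^{\pm1}$. Therefore $F'=H^{-1}\tilde GH$ is admissible with data $(hH,v,K,\chi,b)$, and $|F'-F|\to0$. Since $g_{ij}$ commutes with $G$, \eqref{tv} gives, for every $u\in L^2$,
\[
\m_{F'}(u)=\m_G(\hat u\circ h^{-1})\to\m_G(\hat u\circ g_{ij})=\m_F(u)
\]
in total variation. Finally, for $u\in\cV$, $E(\hat u\circ h^{-1})\to E(\hat u\circ g_{ij})$ uniformly. Because $g_{ij}$ commutes with $\Gamma_\xi$, this limit does not change if $\hat u$ is replaced by its average over $\Gamma_\xi$. It is therefore close to $\cP_{ij}E\hat u$.
\end{proof}

\begin{lemma}\label{doeblin}
There is a finite product $\cP$ of the operators $\cP_{ij}$ such that $\cP^l\Phi\to\int\Phi$ uniformly, for every continuous $\Phi$.
\end{lemma}

\begin{proof}
View the operators as transition kernels. By \eqref{odd}, $g_\beta(-g_\beta(x))=-x$, so $r$ always belongs to the support of $\cP_{ij}^2(r,\cdot)$.

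Suppose that $r_i\geq1/(2n)$. Then $g_{ij}$ acts as the translation $x\mapsto x+ia$ during both steps of $\cP_{ij}^2$. The new value of $\sqrt{r_j}$ is distributed as $|\sqrt{r_j}+a\zeta'+a\zeta''|$, with $\zeta',\zeta''$ independent and uniform on the unit circle. The law of $a\zeta'+a\zeta''$ has density $\pi^{-2}|x|^{-1}(4a^2-|x|^2)^{-1/2}$, which is bounded below on the disc of radius $2a$. Hence the law of the new $r_j$ dominates a fixed multiple of Lebesgue measure on $\{s\geq0:|\sqrt s-\sqrt{r_j}|\leq a\}$. The sum $r_i+r_j$ and the other coordinates do not change.

Let $\cP_0$ be the product of all the $\cP_{ij}^2$. From any $r$ we can reach the barycentre in a bounded number of the moves just described. To do so, pick $i$ with $r_i\geq1/n$, decrease the other coordinates to $0$, and then increase them to $1/n$. Each factor of $\cP_0$ may also leave the point where it is. So for some $l_0$ the barycentre belongs to the support of $\cP_0^{l_0}(r,\cdot)$ for all $r$. By compactness, $\inf_r\cP_0^{l_0}(r,B)>0$ for every open neighbourhood $B$ of the barycentre.

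If $B$ is small, then for $r\in B$ the kernel $\cP_{12}^2\cdots\cP_{1n}^2(r,\cdot)$ dominates a fixed multiple of Lebesgue measure on $B$. Thus, for $\cP=\cP_0^{l_0}\cP_{12}^2\cdots\cP_{1n}^2$, all the measures $\cP(r,\cdot)$ dominate one measure of mass $c>0$. This is Doeblin's condition: $\cP$ multiplies the oscillation of a real function by at most $1-c$. As it also preserves the mean, the lemma follows.
\end{proof}

\subsection{Conclusion of the proof}

For $u\in\cV$ the function $E\hat u$ has zero mean. By Lemmas \ref{move} and \ref{doeblin}, finitely many spectral approximations lead to an admissible map for which $\sup|E\hat u|<\varepsilon/4$ for all $u\in\cV$. Approximate each $\hat u$ uniformly within $\varepsilon/4$ by a polynomial. Apply Lemma \ref{change} once more, with $L$ given by Lemma \ref{equi} and $\eta$ small. These two lemmas give iii) and iv) of Proposition \ref{step}, and Remark \ref{chain} gives i) and ii). \qed

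\section{The case of the three dimensional sphere}\label{three}

Let $F$ be admissible with data $(H,\omega)$. Suppose that $f\in C^2(M)$ is invariant under $V_\omega$. Both weights of this circle action are at least $2$, so a nontrivial isotropy group rotates the normal planes of the circles $r=0$ and $r=1$. Hence $df$ vanishes on these circles. Since $|\partial_r|=O((r(1-r))^{-1/2})$, we get
\begin{equation}\label{poles}
\sup_{0<r<1}|\partial_rf|\leq C\|f\|_{C^2},
\end{equation}
with $C$ independent of $\omega$.

In what follows, $\omega'\to\omega$ through rational vectors not proportional to $\omega$. The weights of $\omega'$ then tend to infinity, and $E_{\omega'}f\to Ef$ in $C^k$ for every $f\in C^k(M)$.

\begin{lemma}\label{tilt}
For $\omega'$ close to $\omega$, the data $(H,\omega')$ define an admissible map $F'$, and $F'$ tends to $F$ spectrally. Moreover $\partial_rE_{\omega'}\rho\geq c/2$, where $c$ is the infimum in \eqref{twist}.
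\end{lemma}

\begin{proof}
The vector field depends linearly on $\omega'$, so $|F'-F|\to0$. Put $P=E_\omega\rho$. Then $\partial_rE\rho=E\partial_rP\geq c$, and \eqref{poles} applied to $E_{\omega'}\rho-E\rho$ gives the last assertion.

On $O=\{0<r<1\}$ the function $\rho\,\partial_rP/P-\partial_r\rho$ has zero average on the orbits of $V_\omega$. It therefore equals $V_\omega\psi$ for some smooth $\psi$. Put $X'=V_{\omega'}/\rho$ and $Y'=\partial_r+\psi X'$. Then
\[
[Y',X']=-(\partial_r\log\rho+X'\psi)\,X' .
\]
For $\omega'=\omega$ the factor is $-\partial_rP/P$, which has no zero. Lemma \ref{cont} applies with $v=0$ and $\mu'=\rho\mu$.
\end{proof}

Fix $\delta>0$ and a smooth $\beta$ that is positive on $(\delta,1-\delta)$ and zero elsewhere. Let $g=g_\beta$ be the map of Case II. In the coordinates $r$ and $\vartheta=\chi\cdot\theta$ it induces a map of the annulus that does not depend on $\chi$. After multiplying $\beta$ by a small constant, we may assume that $\partial_r(r\circ g)>0$. Put
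\[
\cP\Phi=E(\Phi\circ g),\qquad\Phi_u=E(\rho\hat u).
\]

\begin{lemma}\label{move3}
Let $\cV$ be a finite set of continuous functions. For $\omega'$ close to $\omega$, the map $F'$ of Lemma \ref{tilt} is also admissible with data $(hH,\omega')$, for a suitable $h$ with $h^*\Omega=\Omega$. For $u\in\cV$, the new functions $\Phi_u$ can be made uniformly as close as we wish to $\cP\Phi_u$.
\end{lemma}

\begin{proof}
Let $\chi$ be primitive with $\chi\cdot\omega'=0$, and put $P'=E_{\omega'}\rho$. We have
\[
\partial_r(P'\circ g)=(\partial_rP')\circ g\;\partial_r(r\circ g)+(\partial_\vartheta P')\circ g\;\partial_r(\vartheta\circ g).
\]
On $\Gamma_\chi$-invariant functions, $\partial_\vartheta=V_{\chi/|\chi|^2}$. Thus $\partial_\vartheta P'\to0$ uniformly as $\omega'\to\omega$. Also $g$ is the identity outside $\{\delta\leq r\leq1-\delta\}$. By Lemma \ref{tilt}, $\inf\partial_r(P'\circ g)>0$ for $\omega'$ close to $\omega$. Fix such an $\omega'$, for which in addition $E_{\omega'}(\rho\hat u)$ is uniformly close to $\Phi_u$ for $u\in\cV$.

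Proposition \ref{approx}, on a tube containing $H(\overline Q_{\Lambda+1})$, gives maps $h$ with $h^{-1}\to g$ in $C^2(M)$. They preserve $\Omega$ and $V_{\omega'}$, so replacing $H$ by $hH$ does not change the vector field. The new density is $\rho\circ h^{-1}$, and its average is $P'\circ h^{-1}$. By \eqref{poles}, condition \eqref{twist} holds when $h^{-1}$ is close to $g$. The new $\Phi_u$ equals $E(E_{\omega'}(\rho\hat u)\circ h^{-1})$, which is close to $\cP\Phi_u$.
\end{proof}

\begin{lemma}\label{l2}
If $\Phi$ has zero mean on $[0,1]$, $|\Phi|\leq C$ and $\delta\leq1/16$, then $\|\cP^{2l}\Phi\|_{L^2}\leq4C\sqrt\delta$ for all large $l$.
\end{lemma}

\begin{proof}
By \eqref{odd}, $\cP$ is a self-adjoint contraction of $L^2[0,1]$. So $\cP^{2l}\Phi$ converges to a function $\Phi_\infty$ with $\cP^2\Phi_\infty=\Phi_\infty$. It has zero mean and is bounded by $C$. Since $\|\cP\Phi_\infty\|=\|\Phi_\infty\|$, the function $\Phi_\infty(r\circ g)$ depends only on $r$.

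Let $r_0\in(\delta,1-\delta)$. If $r$ were constant on the curve $\{r\circ g=r_0\}$, preservation of area would force $g$ to preserve the circle $\{r=r_0\}$. But $g$ moves the points of this circle with $\operatorname{Re}x=0$ radially. Hence $r$ and $r\circ g$ are local coordinates at some point of the curve, and $\Phi_\infty$ is almost everywhere constant near $r_0$.

It follows that $\Phi_\infty$ is constant on $(\delta,1-\delta)$. This constant has modulus at most $2\delta C/(1-2\delta)$, because the mean is zero. Thus $\|\Phi_\infty\|\leq3C\sqrt\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step} for $n=2$]
The operations above do not change $\min\rho$, $\max\rho$ or $\sup|\hat u|$. For $u\in\cV$ the function $\Phi_u$ has mean $\int u\,d\mu=0$. Choose $\delta$ small, and then $l$ as in Lemma \ref{l2}. Apply Lemma \ref{move3} $2l$ times and Lemma \ref{tilt} once more. We reach an admissible $F'$, with data that we again call $(H,\omega)$, for which $\|E_\omega(\rho\hat u)\|_{L^2(\mu)}$ is as small as we wish for all $u\in\cV$.

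The projection of $\hat u$ on the $V_\omega$-invariant functions in $L^2(\rho\mu)$ is $E_\omega(\rho\hat u)/E_\omega\rho$. Hence
\[
\|u-\Pi_{F'}u\|^2\leq\frac{\|E_\omega(\rho\hat u)\|^2_{L^2(\mu)}}{\min\rho},
\]
which gives iii). Properties i) and ii) follow from Remark \ref{chain}.
\end{proof}

\end{document}
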